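\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\newcommand{\Mb}{\overline{\mathcal M}_{1,1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}

\title[Infinite monodromy over the integers]{A motivic local system of infinite monodromy on the projective line minus three points over $\Z$}
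\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a local system of geometric origin on $\PP^1-\{0,1,\infty\}$ which has infinite semisimple monodromy and good reduction at every prime. Its $\ell$-adic realization is lisse over $\Z[1/\ell]$ for all $\ell$, and is crystalline at $\ell$ for odd $\ell$. The main step is a computation of vanishing cycles at $2$. We deduce that for all but finitely many primes $\ell$ there is a non-solvable three point cover with good reduction outside $\ell$.
\end{abstract}

\maketitle

\section*{Introduction}
Fontaine \cite{fon} and Abrashkin \cite{abr} proved that there is no non-zero abelian scheme over $\Z$. The wider problem of finding the varieties and motives with good reduction at all primes is discussed in \cite{bmp} and \cite{che}. By their theorem and Minkowski's, there is exactly one hyperbolic curve over $\Z$, namely
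$$U=\PP^1_{\Z}-\{0,1,\infty\}.$$
So the one-parameter form of the problem is the following question. \emph{Does $U$ carry a local system of geometric origin with non-trivial semisimple monodromy and no bad prime?}

The classical sources of local systems give none. The scheme $U$ has no non-trivial connected finite \'etale cover, see \cite{iha}. It carries no non-zero abelian scheme, because it has a point over $\Z[\frac{1+\sqrt5}2]$, and Fontaine's theorem holds over this ring too. The polylogarithm sheaves of \cite{del3} have no bad prime, but they are iterated extensions of geometrically constant sheaves. The Legendre family is bad at $2$. Keller and Pagano \cite{kp} and Chenal \cite{chl} recently found regular proper arithmetic surfaces with a section and infinite fundamental group, but such a surface cannot be smooth over $\Z$.

We answer the question affirmatively, and we know of no earlier example. In the first section we define a piece $L_\ell$ of the middle cohomology of an explicit family of $14$-folds. We prove that it is lisse on $U[1/\ell]$, and crystalline at $\ell$ for odd $\ell$, see Theorem \ref{thm1}. Only the prime $2$ is difficult. There the vanishing cycles are controlled by the invariants of $\Aut(E)$ in $\Sym^{10}H^1(E)$, for $E$ the supersingular elliptic curve, and these invariants are zero.

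In the second section we prove that the monodromy of $L_\ell$ is Zariski dense in a non-trivial connected semisimple group, see Theorem \ref{thm2}. This comes from the cusp form of level one and weight $16$. Our use of fibre powers of elliptic curves, and the projector defining $L_\ell$, follow Deligne \cite{del1} and Scholl \cite{sch}.

A Galois cover of $\PP^1$ branched at three points has potentially good reduction at the primes not dividing the order of its group, see \cite[XIII]{sga1}. For a non-solvable group this leaves at least three possible bad primes. In the last section we obtain non-solvable covers with good reduction outside a single prime, see Theorem \ref{thm3}.

Good reduction at $2$ is proved for the local system. We do not construct a smooth projective family over all of $U$ which realizes it, and we do not prove that $L_2$ is crystalline at $2$.

\section*{Notation and conventions}
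Let $R=\Z[t,\frac1{t(1-t)}]$, so that $U=\Spec R$, and let $K=\Q(t)$. We write $P_1,P_2,P_3,P_4$ for the disjoint sections $0,1,\infty,t$ of $\PP^1_R$. The stack $\Mb$ of stable pointed curves of genus one is smooth and proper over $\Z$. Let $\mc V$ be the extension by zero to $\Mb[1/\ell]$ of $\Sym^{10}R^1\pi_*\Ql$, where $\pi$ is the universal elliptic curve. For cohomology and proper base change on stacks we refer to \cite{ols} and \cite{lo}.

Let $S$ be a strictly henselian trait of generic characteristic $0$ on which $\ell$ is invertible, and let $R\Phi$ be the vanishing cycles functor over $S$. We use the following facts from \cite[XIII]{sga7} and \cite[Th.\ finitude, \S3]{sga45}.
\begin{enumerate}[({V}1)]
\item $R\Phi$ preserves constructibility, and commutes with smooth pull-back, proper push-forward and dominant change of trait.
\item If $j$ is the inclusion of the complement of a relative normal crossing divisor in a smooth $S$-scheme, and $\mc F$ is lisse, then $R\Phi(j_!\mc F)=0$.
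\end{enumerate}
Tameness is automatic in (V2), since the generic characteristic is $0$.

A \emph{Weierstrass curve} is a pointed curve given locally on the base by
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,$$
with no condition on the discriminant. For $n=(r,s,w)$, the substitution $(x,y)\mapsto(x+r,y+sx+w)$ changes $a=(a_i)$ into $a\cdot n=(\alpha_i)$, where
\begin{equation}\label{eqalpha}
\begin{aligned}
\alpha_1&=a_1+2s,\qquad \alpha_2=a_2-sa_1+3r-s^2,\qquad \alpha_3=a_3+ra_1+2w,\\
\alpha_4&=a_4-sa_3+2ra_2-(w+rs)a_1+3r^2-2sw,\\
\alpha_6&=a_6+ra_4+r^2a_2+r^3-wa_3-w^2-rwa_1 .
\end{aligned}
\end{equation}
With the usual $b_i,c_4,\Delta$ of \cite[III.1]{sil}, we also have
\begin{align*}
b_6(a\cdot n)&=b_6+2rb_4+r^2b_2+4r^3,\\
b_8(a\cdot n)&=b_8+3rb_6+3r^2b_4+r^3b_2+3r^4.
\end{align*}
Subtracting the second equation from $r$ times the first gives a monic equation for $r$. Together with the formulas for $\alpha_2$ and $\alpha_6$, this shows that
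\begin{equation}\label{eqint}
r,s,w\text{ are integral over }\Z[a,\,a\cdot n].
\end{equation}
For any scalar $u$ we put $u*a=(u^ia_i)$ and $u*n=(u^2r,us,u^3w)$. Then $u*(a\cdot n)=(u*a)\cdot(u*n)$.

\section{The local system has no bad prime}
Let $M\to U[1/2]$ be the space of $14$-tuples $(e_1,\dots,e_4,x_1,\dots,x_{10})$ of distinct points of $\A^1-\{0,1,t\}$. Thus $M=M_{0,18}[1/2]$. Put $q(x)=\prod_i(x-e_i)$, and let $X\to M$ be the finite \'etale cover
$$y_j^2=q(x_j)\quad(1\le j\le10),\qquad z_0^2=q(0),\quad z_1^2=q(1),\quad z_t^2=q(t).$$
The group $\mathfrak S_4\times(\{\pm1\}^{10}\rtimes\mathfrak S_{10})$ acts on $X$ over $U[1/2]$, by permuting the $e_i$, changing the signs of the $y_j$, and permuting the pairs $(x_j,y_j)$. Let $\varepsilon$ be the character which is trivial on $\mathfrak S_4$, the product on $\{\pm1\}^{10}$, and the sign on $\mathfrak S_{10}$. We define a representation of $\mathrm{Gal}(\overline K/K)$ by
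\begin{equation}\label{eqL}
L_\ell:=\im\bigl(H^{14}_c(X_{\overline K},\Ql)\to H^{14}(X_{\overline K},\Ql)\bigr)^{\varepsilon}.
\end{equation}
This section is devoted to the following theorem.

\begin{thm}\label{thm1}
For every prime $\ell$, the representation $L_\ell$ extends to a lisse sheaf on $U[1/\ell]$. If $\ell$ is odd and $F/\Ql$ is finite, then its fibre at any point of $U(\mc O_F)\subset U(F)$ is a crystalline representation of $\mathrm{Gal}(\overline F/F)$.
\end{thm}

We first dispose of the odd primes.

\begin{lem}\label{lemcomp}
The scheme $X$ is the complement of a relative normal crossing divisor in a smooth projective $U[1/2]$-scheme $\bar f:\overline X\to U[1/2]$. Hence $L_\ell$ extends to a lisse subquotient of $R^{14}\bar f_*\Ql$ on $U[1/2\ell]$.
\end{lem}
\begin{proof}
Over $M_{0,4}=U$, the forgetful map $\overline M_{0,18}\to\overline M_{0,4}$ is smooth and projective, and the boundary is a relative normal crossing divisor. The cover $X\to M$ is Galois of degree $2^{13}$, hence tame. By \cite[Thm.~7.6]{ill}, it extends to a finite Kummer \'etale cover of this compactification, which is then log smooth over $U[1/2]$. By \cite[Thm.~5.10]{niz}, a log blow-up makes all its characteristic monoids free. This gives $\overline X$. The map in (\ref{eqL}) factors through $H^{14}(\overline X_{\overline K},\Ql)$, whence the last assertion.
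\end{proof}

From now until the proof of Theorem \ref{thm1}, $\ell$ is odd. We fix a strictly henselian trait $S$ which dominates $\Spec R_{(2)}$ and has algebraically closed residue field $k$.

We construct a complete family of curves of genus one over $R$. For sections $h$ of $\mc O_{\PP^1}(2)$ and $f$ of $\mc O_{\PP^1}(4)$, the equation
$$F:=y^2+hy-f=0$$
defines a double cover $C$ of $\PP^1$ in the total space of $\mc O(2)$. It is connected, and its dualizing sheaf is trivial. We consider such curves together with points $p_i=(P_i,\eta_i)\in C$ for $1\le i\le4$. A unique translation of $y$ by a section of $\mc O(2)$ achieves $\eta_1=\eta_2=\eta_3=0$. Then
$$f=x(x-1)(\lambda x+\mu),\qquad t(t-1)(\lambda t+\mu)=\eta_4^2+h(t)\eta_4,$$
and the second equation determines $\mu$. So the normalized data form an affine space $\A^5_R$, with coordinates $h_0,h_1,h_2,\eta_4,\lambda$. Scaling $y$ gives an action of $\Gm$ with weights $(1,1,1,1,2)$. Put
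$$T=\A^5_R-\{0\},\qquad B=[T/\Gm].$$
The stack $B$ is proper over $R$, and carries a family $\mc C\to B$.

All geometric fibres of $\mc C$ are reduced. Indeed, if $F=(y-g)^2$, then the section $g$ of $\mc O(2)$ vanishes at $P_1,P_2,P_3$, so we are at the origin of $\A^5$. A fibre is therefore a smooth, nodal or cuspidal irreducible curve of genus one, or the union of two sections of $\mc O(2)$. In the latter case it has two nodes, or it is isomorphic to the tacnodal curve $y(y+x^2)=0$.

\begin{lem}\label{lemjac}
Let $Y$ be a normal noetherian scheme. Let $\pi:\mc D\to Y$ be a flat proper family of geometrically reduced and connected curves with trivial dualizing sheaves, smooth over a dense open subset $Y^\circ$. Then the Jacobian of $\mc D|_{Y^\circ}$ extends, uniquely up to unique isomorphism, to a Weierstrass curve $W$ over $Y$ whose invariant differentials form the line bundle $\pi_*\omega_{\mc D/Y}$. Near a point with geometrically irreducible fibre, $\mc D\cong W$ \'etale locally on $Y$.
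\end{lem}
\begin{proof}
Two equations with the same invariant differential differ generically by some $n=(r,s,w)$, and $n$ is regular by (\ref{eqint}) and normality. This gives uniqueness.

For existence we may therefore assume that there is a section $e$ in the smooth locus. On each fibre $H^0(\mc O(-me))=0$ for $m\geq1$. By duality, $\pi_*\mc O(me)$ is locally free of rank $m$ and commutes with base change. So locally there are functions $x,y$ with poles of exact orders $2,3$ along $e$, and after scaling they satisfy a Weierstrass equation. Its invariant differential generates $\omega_{\mc D/Y}$ along $e$, hence generates $\pi_*\omega_{\mc D/Y}$. On an irreducible fibre $\mc O(3e)$ is very ample, which gives the last assertion.
\end{proof}

The construction contracts the components not meeting $e$. Thus it turns our curve with two nodes into a nodal cubic, and it turns $y(y+x^2)=0$ into $y^2=x^3$. By uniqueness it commutes with smooth base change, so we get a Weierstrass curve over $B$.

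Next we attach a complex $\mc G_Y$ to any Weierstrass curve $W$ over any base $Y$. Let $a$ be a local equation of $W$. Let $M'\to\Mb$ be an \'etale chart on which the universal curve has an equation $a'$. Consider
\begin{equation}\label{eqZ}
Z=\{(u,n)\mid a\cdot n=u*a'\}\subset Y\times M'\times\A^1\times\A^3 ,
\end{equation}
where $u$ is not required to be invertible. For a unit $v$, replacing $a'$ by $v*(a'\cdot m)$ corresponds to $(u,n)\mapsto(u/v,\,n\,(u*m))$, and replacing $a$ by $v*(a\cdot m)$ corresponds to $(u,n)\mapsto(vu,\,v*(m^{-1}n))$. Hence the schemes $Z$ glue to a stack $\widetilde Y$, affine over $Y\times\Mb$, on which $u$ is a section of a line bundle.

We have $u^4c_4'=c_4$ and $u^{12}\Delta'=\Delta$, and $c_4',\Delta'$ generate the unit ideal. With (\ref{eqint}), this shows that $\widetilde Y$ is finite over $Y\times\Mb$. Let $\beta:\widetilde Y\to Y$ and $\gamma:\widetilde Y\to\Mb$ be the projections. When $\ell$ is invertible on $Y$, we put
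$$\mc G_Y:=R\beta_*\gamma^*\mc V .$$
Since $\beta$ is proper, $\mc G_Y$ commutes with any base change. We record three properties.
\begin{enumerate}[(a)]
\item Where $W$ has no cuspidal fibre, $u$ is invertible and $Z$ is the scheme of isomorphisms between the two curves. There $\beta$ is an isomorphism, and $\mc G_Y$ is the pull-back of $\mc V$.
\item If $W$ has a global equation $a$, the locus $u=0$ is the product $Q\times\Mb$, where $Q=\{n\mid a\cdot n=0\}\subset Y\times\A^3$. Indeed, on this locus a change of $a'$ does not move $n$.
\item If $a=0$, then $u=0$ and $n=0$ at every geometric point of $Z$, by (\ref{eqalpha}). So $\widetilde Y$ is a thickening of $Y\times\Mb$.
\end{enumerate}

We are going to show that $R\Phi(\mc G_{T_S})=0$. Fix $b\in T_S(k)$, with fibre $C$. Call a singular point $c$ of $C$ \emph{marked} if it is one of the $p_i$; the index $i$ is then unique. Let $\mathfrak m$ be the maximal ideal of $\mc O_{C,c}$, and put
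$$D_c=\begin{cases}\mc O_{C,c}/(F_x,F_y)&\text{if $c$ is not marked,}\\ \mathfrak m/\mathfrak m(F_x,F_y)&\text{if $c$ is marked.}\end{cases}$$
This is the space of first order deformations of the germ of $C$ at $c$, with a section through $c$ in the marked case. Let $\kappa$ be the Kodaira--Spencer map from the tangent space of $T_k$ at $b$ to $\bigoplus_cD_c$.

\begin{lem}\label{lemks}
Either $\kappa$ is surjective, or $C$ is irreducible with an unmarked cusp $c$ and $\kappa$ is surjective modulo the socle of the ring $D_c$.
\end{lem}
\begin{proof}
We may drop the normalization $\eta_1=\eta_2=\eta_3=0$. A tangent vector is then a section $\delta F=y\,\delta h-\delta f$ of $\mc O_C(4)$, which is arbitrary, together with variations $\delta\eta_i$ subject to
\begin{equation}\label{eqtan}
\delta F(p_i)+\delta\eta_i\,F_y(p_i)=0 .
\end{equation}
Its image in $D_c$ is $\delta F$ if $c$ is not marked, and $\delta F+\delta\eta_iF_y$ if $c=p_i$. Note that $F_y=h$, as $k$ has characteristic $2$.

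Suppose that $h\ne0$. Then $F_y$ cuts out a finite subscheme $\Sigma\subset C$ containing the singular points. As $H^1(C,\mc O_C(2))=0$, the restriction of $\delta F$ to $\Sigma$ can be prescribed. Given representatives $d_c$ of elements of the $D_c$, choose $\delta F$ congruent to $d_c$ modulo $F_y$ at each $c$, and zero at the remaining points of $\Sigma$. Then (\ref{eqtan}) holds for $p_i\in\Sigma$ and any $\delta\eta_i$, and it can be solved for $\delta\eta_i$ when $p_i\notin\Sigma$. At a marked point, a suitable $\delta\eta_i$ makes $\delta F+\delta\eta_iF_y\equiv d_c$ modulo $\mathfrak mF_y$. Hence $\kappa$ is surjective.

Suppose that $h=0$. Then $df$ is a non-zero section of $\Omega^1_{\PP^1}(4)$ with one double zero. Choose a new coordinate $x$ for which this zero is $0$ and all $P_i$ are finite. After translating and scaling $y$, the curve is $y^2=x^3$, with normalization $(x,y)=(z^2,z^3)$. Now (\ref{eqtan}) says that $\delta F$ is a polynomial in $z$ of degree at most $8$, without linear term, which vanishes at the four distinct values $z(p_i)$.

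If the cusp is not marked, $D_c$ has the basis $1,z^2,z^3,z^5$, and $z^5$ spans the socle. The multiples of $\prod_i(z-z(p_i))$ of degree at most $8$ take every value modulo $z^4$. So $\kappa$ is surjective modulo the socle. If the cusp is $p_j$, then $D_c=z^2k[z]/z^6k[z]$. The multiples of $z^2\prod_{i\ne j}(z-z(p_i))$ of degree at most $8$ surject onto it.
\end{proof}

\begin{lem}\label{lemversal}
If $\kappa$ is surjective, then $R\Phi(\mc G_{T_S})_b=0$.
\end{lem}
\begin{proof}
Suppose first that $C$ has at most nodes. \'Etale locally at a node $c$, the family is $xy=\delta_c$, for a function $\delta_c$ on the base. If $c$ is marked, then $\delta_c=x_cy_c$, where $(x_c,y_c)$ are the coordinates of the section. The surjectivity of $\kappa$ says that the $d\delta_c$ for unmarked $c$, together with the $dx_c,dy_c$ for marked $c$, are linearly independent. So near $b$ the singular fibres lie over a relative normal crossing divisor. We conclude by (a) and (V2).

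Otherwise $C$ has a single singular point $c$, a cusp or a tacnode. Accordingly, let $A$ be the affine space over $S$ parametrizing the projective curves
\begin{align*}
y^2+a_1xy+a_3y&=x^3+a_2x^2+a_4x+a_6,\quad\text{or}\\
y^2+(x^2+h_1x+h_0)y&=f_3x^3+f_2x^2+f_1x+f_0,
\end{align*}
the latter taken in the total space of $\mc O(2)$. If $c$ is marked, we omit the constant term and mark $(0,0)$. Giving $(x,y)$ the weights $(2,3)$, respectively $(1,2)$, makes this family $\Gm$-equivariant with positive weights on $A$. Its fibre at $0\in A(k)$ is isomorphic to $C$. For both singularities, $D_c$ has the basis $1,x,y,xy$ in the unmarked case and $x,y,xy,x^2$ in the marked case. So the Kodaira--Spencer map of $A$ at $0$ is surjective as well.

Let $\mathfrak M$ be the algebraic stack of proper curves over $S$, with an arbitrary section if $c$ is marked. We claim that its tangent space at $C$ is $D_c$. The kernel of the map from this tangent space onto $D_c$ is $H^1(C,\Theta)$, where $\Theta$ is the sheaf of derivations of $\mc O_C$, required to preserve $\mathfrak m$ in the marked case. This group is dual to $\mathrm{Hom}(\Theta,\mc O_C)$. The $\Gm$-action gives a section $\xi$ of $\Theta$, equal to $z\partial_z$ in a suitable coordinate on the normalization of each component. For $\varphi:\Theta\to\mc O_C$, the function $\varphi(\xi)$ is constant and vanishes at the smooth point $z=\infty$. Hence $\varphi(\xi)=0$, and so $\varphi=0$. This proves the claim.

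Thus $T_S\to\mathfrak M$ and $A\to\mathfrak M$ have smooth sources and are surjective on tangent spaces at $b$ and $0$. They are therefore smooth at these points. So there is a scheme, smooth over both $T_S$ and $A$ and with a point above $(b,0)$, over which the two families are isomorphic. Their Weierstrass curves are then isomorphic by Lemma \ref{lemjac}. By (V1), it remains to show $R\Phi(\mc G_A)_0=0$.

By Lemma \ref{lemA1} we may restrict $\mc G_A$ to the zero section $S\subset A$. There the Weierstrass curve is $y^2=x^3$. By (c), the restriction is the direct image of $\mc V$ under $\Mb\times S\to S$. Its vanishing cycles are zero by (V1) and (V2).
\end{proof}

The next lemma is the only place in this section where the exponent $10$ matters.

\begin{lem}\label{lemkey}
If $C$ is irreducible with an unmarked cusp and $\kappa$ is surjective modulo the socle, then $R\Phi(\mc G_{T_S})_b=0$.
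\end{lem}
\begin{proof}
By Lemma \ref{lemjac}, over an \'etale neighborhood $Y$ of $b$ the family has a Weierstrass equation $a$ with $a(b)=0$. Then $D_c=k[x,y]/(x^2,y^2)$, the socle is spanned by $xy$, and
$$\kappa=xy\,da_1+y\,da_3+x\,da_4+da_6 .$$
The hypothesis says that $da_3,da_4,da_6$ are linearly independent at $b$.

By (c), the reduced fibre of $\beta$ at $b$ is $\Mb\otimes k$. By (V1), we have
\begin{equation}\label{eqpush}
R\Phi(\mc G_Y)_b=R\Gamma\bigl(\Mb\otimes k,\,R\Phi(\gamma^*\mc V)\bigr).
\end{equation}
We describe $\widetilde Y$ along this fibre. Regard the $\alpha_i$ of (\ref{eqalpha}) as functions on $P=Y\times\A^3$. At the point $(b,0)$ of $P_k$ we have
$$d\alpha_2=da_2+dr,\quad d\alpha_3=da_3,\quad d\alpha_4=da_4,\quad d\alpha_6=da_6,$$
and these are linearly independent. So the common zero scheme $P_0$ of $\alpha_2,\alpha_3,\alpha_4,\alpha_6$ is smooth over $S$ at $(b,0)$. After passing to an \'etale neighborhood, there is a retraction $\rho:P\to P_0$ such that $(\rho,\alpha_2,\alpha_3,\alpha_4,\alpha_6):P\to P_0\times\A^4$ is \'etale. Put $g=\alpha_1|_{P_0}$. Then $\alpha_1-\rho^*g$ lies in the ideal $(\alpha_2,\alpha_3,\alpha_4,\alpha_6)$.

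Let $Z'\subset P\times M'\times\A^1$ be defined by the four equations $\alpha_i=u^ia_i'$ with $i\geq2$. It is \'etale over $P_0\times M'\times\A^1$. On $Z'$ we have $\alpha_1=g+u^2g'$ for some function $g'$. So the chart $Z$ of (\ref{eqZ}) is cut out in $Z'$ by
\begin{equation}\label{equv}
uv=g,\qquad\text{where }v=a_1'-ug' .
\end{equation}
Let $z\in Z(k)$ lie over $b$. If $a_1'(z)\ne0$, then $Z\to M'_S$ is smooth at $z$ by (\ref{equv}), so $R\Phi(\gamma^*\mc V)_z=0$ by (V1) and (V2).

In characteristic $2$ the function $a_1'$ is the Hasse invariant. It vanishes only at the supersingular curve $E$, and its zero is simple, see \cite[\S12.4]{km}. Let $z$ now be a point corresponding to $E$. As $\mc V$ is lisse at $E$, (\ref{eqpush}) becomes
\begin{equation}\label{eqinv}
R^i\Phi(\mc G_Y)_b=\bigl(R^i\Phi(\Q_{\ell,\widetilde Y})_z\otimes\Sym^{10}H^1(E,\Ql)\bigr)^{\Aut(E)} .
\end{equation}

\smallskip
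\noindent\underline{Claim:} $\Aut(E)$ acts trivially on $R^i\Phi(\Q_{\ell,\widetilde Y})_z$.

\noindent\underline{Proof of Claim:} Let $D\subset\widetilde Y$ be the locus $u=0$. The localized first Chern class of the section $u$ is a morphism $\Q_{\ell,D}(-1)[-2]\to\Q_{\ell,\widetilde Y}$ on the stack $\widetilde Y$. It induces an $\Aut(E)$-equivariant map
$$R^{i-2}\Phi(\Q_{\ell,D})_z(-1)\to R^i\Phi(\Q_{\ell,\widetilde Y})_z .$$
Since the zero of $a_1'$ is simple, $(\rho,u,v):Z'\to P_0\times\A^2$ is \'etale at $z$. So this map is surjective by (\ref{equv}) and Lemma \ref{lemA2}. By (b) we have $D=Q\times\Mb$. Hence the vanishing cycles of $D$ are pulled back from the scheme $Q$, and $\Aut(E)$ acts trivially on them. The claim follows.
\smallskip

It remains to show that $\Sym^{10}H^1(E,\Ql)$ has no invariants. The group $\Aut(E)\cong\mathrm{SL}_2(\F_3)$ acts faithfully on $H^1(E,\Ql)$ with determinant $1$. Apart from $\pm1$, it has $22$ elements, of orders $3$, $4$ and $6$. If such an element has eigenvalues $\zeta^{\pm1}$, then $\zeta^{12}=1$, so its trace on $\Sym^{10}$ is
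$$\frac{\zeta^{11}-\zeta^{-11}}{\zeta-\zeta^{-1}}=-1 .$$
The space of invariants has dimension $(2\cdot11-22)/24=0$. Hence (\ref{eqinv}) vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lemcomp}, for odd $\ell$ the fibre of $L_\ell$ at a point of $U(\mc O_F)$ is a subquotient of the cohomology of a variety with good reduction. It is crystalline by \cite{fal}. The same lemma proves the first assertion for $\ell=2$. For odd $\ell$, by that lemma and the purity of the branch locus \cite[X, \S3]{sga1}, it suffices to show that $L_\ell$ is unramified at the prime $(2)$ of $R$.

Lemmas \ref{lemks}, \ref{lemversal} and \ref{lemkey} give $R\Phi(\mc G_{T_S})=0$. By (V1), the vanishing cycles of $\mc G_B$ over the strict henselization of $R_{(2)}$ are zero. Since $B$ is proper, $H^4(B_{\overline K},\mc G_B)$ is unramified at $(2)$. We show that $L_\ell$ is a subquotient of it.

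Let $B^\circ\subset B_K$ be the locus of smooth fibres, and let $\mc C^{10}$ be the tenfold fibre power of $\mc C$ over $B^\circ$. Let $X'\subset\mc C^{10}$ be the open part where the $p_i$ and the ten further points have distinct images in $\PP^1$, none of them a branch point. Over $X'$ we complete the square, and scale $y$ so that $y/x^2=1$ at $p_3$. The equation becomes $y^2=q(x)$ with $q$ monic of degree $4$. This identifies $X'$ with $X_K/\mathfrak S_4$.

Put $V=\mc G_B|_{B^\circ}$. By the K\"unneth formula, the $\varepsilon$-part of the direct image of $\Ql$ under $\mc C^{10}\to B^\circ$ is $V[-10]$. So the $\varepsilon$-part of the map in (\ref{eqL}) factors through
$$H^4_c(B^\circ_{\overline K},V)\to H^4(B_{\overline K},\mc G_B)\to H^4(B^\circ_{\overline K},V),$$
as required.
\end{proof}

\section{The monodromy is infinite}
By Lemma \ref{lemcomp}, formula (\ref{eqL}) in singular cohomology defines a $\Q$-local system $L$ on $U(\C)$, and $L\otimes\Ql$ corresponds to $L_\ell$. It is a subquotient of the variation of Hodge structure $R^{14}\bar f_*\Q$. Let $\Pi$ be its monodromy group.

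\begin{thm}\label{thm2}
The local monodromies of $L$ at $0,1,\infty$ are unipotent. The Zariski closure of $\Pi$ is a non-trivial connected semisimple group.
\end{thm}

We need two lemmas.

\begin{lem}\label{lemunip}
The local monodromies of $L$ are unipotent.
\end{lem}
\begin{proof}
Their eigenvalues are roots of unity by the monodromy theorem. Let $p$ be any prime, and choose $\ell\ne p$. By Theorem \ref{thm1}, $L_\ell$ is lisse on $U\otimes\Z_p^{\mathrm{sh}}$. By Abhyankar's lemma \cite[XIII, \S5]{sga1}, the ramification indices along $0,1,\infty$ of any finite \'etale cover of this scheme are prime to $p$. So the orders of the eigenvalues are prime to $p$. As $p$ is arbitrary, the eigenvalues are $1$.
\end{proof}

\begin{lem}\label{lemnontriv}
The group $\Pi$ is not trivial.
\end{lem}
\begin{proof}
A point of the $15$-dimensional manifold $X(\C)$ gives a curve $y^2=q(x)$ with $14$ points $p$, namely the $(x_j,y_j)$ and $p_1,\dots,p_4$. Let $\iota$ be the involution $y\mapsto-y$. The Jacobian together with the $14$ classes $p-\iota p$ defines a map from $X(\C)$ to the Kuga--Sato orbifold
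$$(\mathrm{SL}_2(\Z)\ltimes\Z^{28})\backslash(\mathbb H\times\C^{14}).$$
If we take $(e_1,0)$ as origin, then $p-\iota p$ corresponds to $2p$. So the fibres of this map are finite of bounded cardinality.

Let $G$ be a non-zero cusp form of level one and weight $16$. The form $G(\tau)\,d\tau\wedge dw_1\wedge\dots\wedge dw_{14}$ is invariant. It is square integrable on the quotient, since the Petersson norm of $G$ is finite. Its pull-back $\Omega$ is thus a non-zero square integrable holomorphic $15$-form on $X(\C)$, and it transforms by $\varepsilon$. Being square integrable, it extends holomorphically to $\overline X(\C)$. Write $\Omega=\Omega_t\wedge dt$, with $\Omega_t\in H^0(\overline X_t,\Omega^{14})^\varepsilon$ depending holomorphically on $t$.

On the top steps $F^{14}$ of the Hodge filtrations, the map $H^{14}_c(X_t,\C)\to H^{14}(X_t,\C)$ is the inclusion of the holomorphic $14$-forms on $\overline X_t$ into the logarithmic ones. Hence $F^{14}L_t=H^0(\overline X_t,\Omega^{14})^\varepsilon$. Up to a constant, the flat hermitian form on $L_t\otimes\C$ given by the cup product restricts to the $L^2$ inner product on this space.

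Suppose that $\Pi$ is trivial. By the theorem of the fixed part \cite[\S4.1]{del2}, $F^{14}L$ is flat, so it has a global flat orthonormal basis $(\omega_i)$. Write $\Omega_t=\sum_ig_i(t)\omega_i$, with $g_i$ holomorphic on $U(\C)$. By Fubini's theorem, each $g_i(t)\,dt$ is square integrable. It therefore extends to a holomorphic $1$-form on $\PP^1(\C)$, and must be zero. This contradicts $\Omega\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The group $\Pi$ is generated by the local monodromies at $0$ and $1$. By Lemmas \ref{lemunip} and \ref{lemnontriv}, its Zariski closure is non-trivial and generated by unipotent subgroups. In particular it is connected and has no non-trivial character. It is reductive by the semisimplicity theorem \cite[Thm.~4.2.6]{del2}. Hence it is semisimple.
\end{proof}

\begin{rmk}
The construction makes sense with any even number $m$ of points $(x_j,y_j)$. Lemma \ref{lemkey} needs $\Sym^mH^1(E)$ to have no invariants. The ring of invariants of the binary tetrahedral group is generated in degrees $6,8,12$, so this means $m\in\{2,4,10\}$. Lemma \ref{lemnontriv} needs a cusp form of level one and weight $m+6$. Only $m=10$ meets both requirements.
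\end{rmk}

\section{Three point covers with a single bad prime}
Let $Y^\circ\to U[1/\ell]$ be a finite \'etale cover, and let $Y$ be the normalization of $\PP^1_{\Z[1/\ell]}$ in it. By Abhyankar's lemma, $Y$ is smooth and projective over $\Z[1/\ell]$, and on every fibre $Y\to\PP^1$ is a tame cover branched at most at $0,1,\infty$. We call it a \emph{three point cover with good reduction outside $\ell$}. If it is Galois, its \emph{geometric group} is the Galois group of a connected component of $Y_{\overline\Q}$ over $\PP^1_{\overline\Q}$.

\begin{prop}
For every prime $p\ne\ell$, the geometric monodromy group of $L_\ell$ on $U_{\overline\F_p}$ is the $\ell$-adic closure of $\Pi$. In particular it is infinite, also for $p=2$.
\end{prop}
\begin{proof}
A connected finite \'etale cover of $U\otimes\Z_p^{\mathrm{sh}}$ has a smooth projective compactification as above, so its geometric fibres are connected. Hence both $\pi_1(U_{\overline\Q})$ and $\pi_1(U_{\overline\F_p})$ surject onto $\pi_1(U\otimes\Z_p^{\mathrm{sh}})$. Now apply Theorems \ref{thm1} and \ref{thm2}.
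\end{proof}

\begin{thm}\label{thm3}
For all but finitely many primes $\ell$, there is a Galois three point cover with good reduction outside $\ell$ whose geometric group is not solvable.
\end{thm}
\begin{proof}
Integral cohomology gives a $\Pi$-stable lattice $\Lambda$ in a fibre of $L$, of rank $N$ say. By Zassenhaus \cite{zas}, there is $d$ such that every solvable subgroup of $\mathrm{GL}_N$ over any field has derived length at most $d$. By Theorem \ref{thm2}, the $d$-th derived group of $\Pi$ contains an element different from $1$. This element is non-trivial modulo almost all $\ell$. For such $\ell$, the image of $\Pi$ in $\mathrm{GL}(\Lambda/\ell\Lambda)$ is not solvable. Neither is its image on the semisimplification of $\Lambda/\ell\Lambda$, as the two differ by a normal $\ell$-subgroup.

Choose a $\Z_\ell$-lattice $\Lambda'$ in $L_\ell$ stable under $\pi_1(U[1/\ell])$. By the Brauer--Nesbitt theorem, the $\Pi$-modules $\Lambda'/\ell\Lambda'$ and $\Lambda/\ell\Lambda$ have the same semisimplification. So the Galois cover of $U[1/\ell]$ trivializing $\Lambda'/\ell\Lambda'$ has non-solvable geometric group.
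\end{proof}

\begin{cor}
For all but finitely many $\ell$, the image of $\pi_1(U_{\overline\Q})$ in $\pi_1(U[1/\ell])$ is not prosolvable. In particular it is strictly larger than the pro-$\ell$ fundamental group of $U_{\overline\Q}$.
\end{cor}
\begin{proof}
The first assertion restates Theorem \ref{thm3}. The pro-$\ell$ fundamental group is a quotient of this image, by the specialization theorem of \cite[XIII]{sga1}.
\end{proof}

\appendix
\section{Two computations of vanishing cycles}
Let $S$ be a trait as in our conventions, with algebraically closed residue field $k$. The first lemma is a special case of the compatibility of nearby cycles with hyperbolic localization, see Richarz \cite{ric}. The second is a form of the Thom--Sebastiani formula for the function $uv$. We prove both in the form needed above.

\begin{lem}\label{lemA1}
Let $\Gm$ act on $A=\A^m_S$ with positive weights $w_1,\dots,w_m$. Let $\mc G$ be a constructible complex on $A$ whose pull-backs to $\Gm\times A$ by the action and by the projection are isomorphic. Then $R\Phi(\mc G)_0=R\Phi(\mc G|_{0_S})$.
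\end{lem}
\begin{proof}
By the excision triangle, we may assume $\mc G|_{0_S}=0$, and we must show that $R\Phi(\mc G)_0=0$. The map $\psi:(x_i)\mapsto(x_i^{w_i})$ is finite and flat, with a single point above the origin. By the trace map, $\mc G$ is a direct summand of $\psi_*\psi^*\mc G$. So we may assume that all weights are $1$.

Let $\sigma$ be the blow-up of $A$ along $0_S$. Then $\mc G=R\sigma_*\sigma^*\mc G$, so it suffices to show that $R\Phi(\sigma^*\mc G)$ vanishes along the exceptional divisor. A standard chart is $\A^1\times\A^{m-1}$, with exceptional divisor $i:\{0\}\times\A^{m-1}\hookrightarrow\A^1\times\A^{m-1}$. By equivariance, there is a complex $\mc H$ on $\A^{m-1}$ and a triangle
$$\sigma^*\mc G\to\mathrm{pr}_2^*\mc H\to i_*\mc H\to$$
on this chart. By (V1), the second arrow becomes an isomorphism after applying $i^*R\Phi$.
\end{proof}

\begin{lem}\label{lemA2}
Let $P_0$ be smooth over $S$, and let $g$ be a function on $P_0$ vanishing at $x\in P_0(k)$. Let $Z\subset P_0\times\A^2$ be given by $uv=g$, let $D\subset Z$ be given by $u=0$, and let $z=(x,0,0)$. Then the localized first Chern class of $u$ induces surjections
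$$R^{i-2}\Phi(\Q_{\ell,D})_z(-1)\to R^i\Phi(\Q_{\ell,Z})_z .$$
\end{lem}
\begin{proof}
Let $Q\subset P_0$ be given by $g=0$, and let $\pi:\overline Z\to P_0$ be the conic bundle $uv=gw^2$. Let $\sigma$ be its section $(0:1:0)$. The coordinate $u$ is a section of $\mc O(1)(-2\sigma)$, whose zero scheme $\overline D$ is the line $u=0$ over $Q$. On the lines $u=0$ and $v=0$ of a singular fibre, this line bundle has degrees $(-1,1)$, while $\mc O(1)$ has degrees $(1,1)$. Hence $1$, $c_1(\mc O(1))$ and the localized class of $u$ define an isomorphism
$$\Ql\oplus\Ql(-1)[-2]\oplus\Q_{\ell,Q}(-1)[-2]\xrightarrow{\ \cong\ }R\pi_*\Ql ,$$
as one checks on stalks.

We apply $R\Phi$ and take stalks at $x$. The first two summands give zero. As $\pi$ is smooth along $\pi^{-1}(x)-\{z\}$, the right side gives $R\Phi(\Q_{\ell,Z})_z$ by (V1). We obtain an isomorphism $R\Phi(\Q_{\ell,Q})_x(-1)[-2]\to R\Phi(\Q_{\ell,Z})_z$. By construction it factors through the map of the lemma, which is therefore surjective.
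\end{proof}

\end{document}
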